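# Fractional diffusion limits for kinetic Fokker–Planck equations in Lipschitz domains with Maxwell boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fractional diffusion limit for the kinetic Fokker–Planck equation with heavy-tailed equilibrium in every bounded Lipschitz domain, in every dimension, with Maxwell reflection at the wall. The same proof covers the Lévy–Fokker–Planck and linear Boltzmann equations. The convergence is strong. The limit is generated by a Dirichlet form on $H^s(\Omega)$, defined through a stationary kinetic extension problem. For the last two models, and for Fokker–Planck on an interval, we compute this form from billiard trajectories. In dimension at least two, the Fokker–Planck limit can be a different operator.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a bounded connected Lipschitz domain with outer normal $n$. Put $\Sigma=\partial\Omega\times\mathbb R^d$, $\Sigma_\pm=\{\pm v\cdot n>0\}$, $v^*=v-2(v\cdot n)n$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. We study
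$$\varepsilon^{2s}\partial_tf+\varepsilon v\cdot\nabla_xf=Lf,\qquad f|_{t=0}=f_{\rm in},\tag{1}$$
with Maxwell's boundary condition
$$f(x,v)=(1-a(x))f(x,v^*)+a(x)\,c_0F(v)\int_{v'\cdot n>0}f(x,v')\,v'\cdot n\,dv'\quad\text{on }\Sigma_-.\tag{2}$$
Here $F$ is the equilibrium of $L$, $c_0^{-1}=\int F\,(v\cdot n)_+dv$, and $a:\partial\Omega\to[0,1]$ is measurable. The equilibrium is a continuous, positive, radial probability density with
$$|v|^\beta F(v)\to c_F>0\ \ (|v|\to\infty),\qquad \beta=d+1+(2s-1)k>d,\qquad 0<s<1 .$$
The parameter $k$ depends on the model, and we put $\nu=\langle v\rangle^{1-k}$. The models are:

- **(FP)** $Lf=\operatorname{div}_v(F\nabla_v(f/F))$, with $F=c_F\langle v\rangle^{-\beta}$ and $k=3$. This covers the whole fractional range $d<\beta<d+4$.
- **(LFP)** $Lf=\operatorname{div}_v(vf)-(-\Delta_v)^sf$, with $\widehat F(\xi)=e^{-|\xi|^{2s}/2s}$ and $k=1$.
- **(B)** $Lf=\nu\,\big(F\int\nu f/\int\nu F-f\big)$, with $k>0$.

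Diffuse reflection in (2) is defined only when $s>1/2$. **If $s\le1/2$ we take $a\equiv0$, and all terms with a factor $a$ are omitted.**

### 1.2 Previous results

In $\mathbb R^d$ all three models converge to the fractional heat equation [MMM, CMT, LP, FT, BM]. To my knowledge, the best results with reflecting walls are the following.

- **(FP).** Béthencourt [Bé] treats the half-line, with a diffuse wall whose emission law has lighter tails than in (2). He asks what happens in higher dimensions, and under mixed specular and diffuse reflection. The problem is also left open in [BF, §1.1].
- **(LFP).** Cesbron [Ce1] treats $a\equiv0$ in half-spaces and balls, and notes extensions to strips and cubes. He leaves general strongly convex domains open, because his proof needs derivative bounds on the billiard flow.
- **(B), $k=1$.** Cesbron, Mellet and Puel treat $a\equiv1$ in a half-space along subsequences [CMP1], and in an interval with uniqueness of the limit [CMP2]. Cesbron [Ce2] treats constant $a\in(0,1)$ in a half-space along subsequences, and $a\equiv0$ under a regularity hypothesis on the billiard flow. Béthencourt and Fournier [BF] prove convergence of the position process in smooth strongly convex domains, for purely diffuse walls and a wide class of emission laws.

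Absorbing walls are studied in [AS, Ce1]. Herda, Pegon and Tristani [HPT] prove hypocoercivity under (2) uniformly in $\varepsilon$, but do not study the limit.

### 1.3 New results

Let $\mathbb R^d_*=\mathbb R^d\setminus\{0\}$, $m(w)=c_F|w|^{-\beta}$ and $T=w\cdot\nabla_x$. On $\Omega\times\mathbb R^d_*$ set
$$\langle U,V\rangle=\iint UVm,\qquad \|U\|_\circ^2=\iint U^2|w|^{1-k}m,\qquad\|U\|_*^2=\iint U^2|w|^{k-1}m .$$
Note that $|w|^{1-k}m=c_F|w|^{-d-2sk}$. On $\Sigma_+$ put $d\mu=(w\cdot n)\,m\,dw\,d\sigma$. Define an operator $\mathsf A$ in $w$, its formal adjoint in $L^2(m)$, and a quadratic form $\mathfrak a$ by this table.

| | $\mathsf A$ | $\mathsf A^*$ | $\mathfrak a(U)$ |
|---|---|---|---|
| (FP) | $m^{-1}\operatorname{div}_w(m\nabla_w\cdot)$ | $\mathsf A$ | $\iint\lvert\nabla_wU\rvert^2m$ |
| (LFP) | $w\cdot\nabla_w-2s$ | $-w\cdot\nabla_w$ | $s\lVert U\rVert_\circ^2$ |
| (B) | $-\lvert w\rvert^{1-k}$ | $\mathsf A$ | $\lVert U\rVert_\circ^2$ |

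An **extension** of $u\in H^s(\Omega)\cap L^\infty$ is a bounded distributional solution $H$ on $\Omega\times\mathbb R^d_*$ of
$$TH=\mathsf A(H-u),\qquad\|H-u\|_\circ<\infty,\tag{3}$$
$$\gamma H(x,w)=(1-a)\,\gamma H(x,w^*)+a\,b(x)\quad\text{on }\Sigma_-,\tag{4}$$
with $b=u|_{\partial\Omega}$. The trace $\gamma H$ is constructed in Lemma 4.

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put $\chi_R(w)=\chi(|w|/R)$ and $\zeta_R=\chi_R-\chi_{1/R}$. Constants $C$ never depend on $a$ or on $\varepsilon\in(0,1)$.

**Theorem 1 (the limit operator).** Every $u\in H^s(\Omega)\cap L^\infty$ has a unique extension $H$. There is a unique continuous bilinear form $\mathcal E$ on $H^s(\Omega)$ such that, for these $u$ and all $\psi\in C^\infty(\overline\Omega)$,
$$\mathcal E(u,\psi)=-\lim_{R\to\infty}\iint\chi_R\,(H-u)\,w\cdot\nabla\psi\;m\,dw\,dx.\tag{5}$$
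It is a symmetric Dirichlet form, and
$$C^{-1}\|u\|_{H^s}^2\le\mathcal E(u,u)+\|u\|_{L^2}^2\le C\|u\|^2_{H^s}.$$

Let $\mathscr A$ be the self-adjoint operator on $L^2(\Omega)$ associated with $\mathcal E$.

**Theorem 2 (the diffusion limit).** Let $f_{\rm in}\in L^2(F^{-1}dx\,dv)$ and $\rho_{\rm in}=\int f_{\rm in}dv$. Let $f_\varepsilon$ be the solution of (1)–(2) given by Proposition 5. Then, for every $t_0>0$,
$$f_\varepsilon\to\big(e^{-t\mathscr A}\rho_{\rm in}\big)F\quad\text{strongly in }L^2\big((0,t_0)\times\Omega\times\mathbb R^d;F^{-1}\big)\quad\text{as }\varepsilon\to0.$$

Let $(X_t,\omega_t)$ be the unit-speed billiard trajectory starting at $(x,\omega)\in\Omega\times\mathbb S^{d-1}$. Let $p_t$ be the product of the values of $1-a$ at its reflection points before time $t$. Put
$$c_{u,\psi}(t)=\iint p_t\,\big(\omega\cdot\nabla\psi(x)\big)\big(\omega_t\cdot\nabla u(X_t)\big)\,dx\,d\omega .$$

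**Theorem 3 (identification).**

(a) For (B), for (LFP), and for (FP) with $d=1$,
$$\mathcal E(u,\psi)=\kappa\int_0^\infty\ell^{-1-2s}\int_0^\ell(\ell-t)\,c_{u,\psi}(t)\,dt\,d\ell\qquad(u,\psi\in C^\infty(\overline\Omega)).\tag{6}$$
The constant $\kappa$ is, respectively, $c_F\Gamma(2s+1)/k$, $\ 2sc_F$, and $2s\,3^{1-4s}c_F/\Gamma(2s)$.

(b) For (FP) with $d\ge2$ and $s>1/2$, we have $\mathcal E(u,\psi)<0$ for all nonnegative, nonzero $u,\psi\in C_c^\infty(\Omega)$ with disjoint supports. If $a\equiv1$ and $\Omega$ is not convex, $\mathcal E$ is therefore not a multiple of the form (6).

For $a\equiv0$, formula (6) is the form of Cesbron's specular diffusion operator:
$$\frac\kappa2\iint\!\int_0^\infty\frac{(u(X_\ell)-u(x))(\psi(X_\ell)-\psi(x))}{\ell^{1+2s}}\,d\ell\,dx\,d\omega .$$
For $a\equiv1$ it is the form of [CMP1], restricted to pairs of points that see each other:
$$\frac{\kappa}{2s(2s-1)}\iint_{[x,y]\subset\Omega}\frac{\big((y-x)\cdot\nabla\psi(x)\big)\big((y-x)\cdot\nabla u(y)\big)}{|x-y|^{d+2s}}\,dx\,dy .$$

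These theorems settle Cesbron's problem of general bounded domains. They answer both of Béthencourt's questions for the equilibrium wall law (2). We do not treat the other emission laws of [Bé, BF], convergence of paths, or rates.

### 1.4 The idea

A related device appears in [CMP2]. There, the diffuse condition on the test function is replaced by the condition that it equal the macroscopic function at the wall. Zero flux is imposed separately, and the limit is identified through its resolvent. On an interval this leads to extension by constants and to Hölder estimates.

Problem (3)–(4) makes the same replacement for the solution itself, at velocities of size $\varepsilon^{-1/k}$. This velocity scale appears in [LP, BM], and (3) is a kinetic analogue of the Caffarelli–Silvestre extension [CS]. We estimate $H$ by comparing it with functions that are *radial in $w$*. Such functions satisfy specular reflection on any boundary, so no regularity of the billiard flow is needed.

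## 2. Traces and well-posedness

Put $h=f/F$, $\mathcal Lh=L(Fh)/F$ and $\Pi h=\int h\nu F/\int\nu F$. The adjoint $\mathcal L^*$ in $L^2(F)$ equals $\mathcal L$ for (FP) and (B), and equals $-v\cdot\nabla-(-\Delta)^s$ for (LFP). It is a Markov generator. Directly from these formulas, for test functions $\phi$ and $R\ge1$,
$$\int\mathcal L^*\phi\;F=0,\qquad\int|\mathcal L^*\chi_R|\,F\le CR^{-2sk}.\tag{7}$$

Let $(O,M,\mathsf G)$ denote either $(\mathbb R^d,F,\mathcal L)$ or $(\mathbb R^d_*,m,\mathsf A)$. For smooth bounded $q$,
$$\mathsf G(q^2)=2q\,\mathsf Gq+2|\mathsf Dq|^2,\tag{8}$$
where $\mathsf D$ is a linear, Hilbert-space-valued operator acting in velocity. The values of $|\mathsf Dq|^2$ are as follows, with $C_{d,s}$ the constant in the kernel of $(-\Delta)^s$.

| | $\mathsf G=\mathcal L$ | $\mathsf G=\mathsf A$ |
|---|---|---|
| (FP) | $\lvert\nabla q\rvert^2$ | $\lvert\nabla q\rvert^2$ |
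| (LFP) | $\frac{C_{d,s}}{2F(v)}\int\frac{(q(v')-q(v))^2}{\lvert v-v'\rvert^{d+2s}}F(v')dv'$ | $sq^2$ |
| (B) | $\frac12\nu(v)\,\Pi[(q-q(v))^2]$ | $\frac12\lvert w\rvert^{1-k}q^2$ |

For $\mathsf G=\mathcal L$ and bounded $q$ we use the known inequality
$$\int(q-\Pi q)^2\nu F\le C\int|\mathsf Dq|^2F.\tag{9}$$
For (B) it is an identity with $C=1$. For (FP) it is the Hardy–Poincaré inequality [BDGV]. For (LFP) it is the Poincaré inequality for stable laws [Ch, GI].

**Smoothing.** Let $D\subset\mathbb R^N$ be a bounded Lipschitz domain. By the cone property there are a finite smooth partition of unity $(\theta_i)$ near $\overline D$ and probability densities $\varphi_i\in C_c^\infty(B_1)$ with the following property: $y+\delta z\in D$ whenever $y\in\overline D\cap\operatorname{supp}\theta_i$, $z\in\operatorname{supp}\varphi_i$ and $0<\delta\le1$. Set
$$S_\delta U(y)=\sum_i\theta_i(y)\int U(y+\delta z)\varphi_i(z)\,dz .$$
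Then $S_\delta U$ is smooth on $\overline D$, $S_\delta$ preserves pointwise bounds, and $S_\delta\to I$ strongly on vector-valued $L^2(D)$.

Constructing traces with shifted mollifiers follows Mischler [Mi]. We only need bounded functions, which avoids the difficulties studied in [NV].

**Lemma 4.** Let $\xi:\mathbb R^d\to\mathbb R^N$ be affine. Suppose $U\in L^\infty(D\times O)$ solves $\xi\cdot\nabla_yU=\mathsf GU+g$, where $g$ is bounded on $D\times K$ for each compact $K\subset O$. Then there is a function $\gamma U$ with $|\gamma U|\le\|U\|_\infty$ such that, for all $\phi\in C_c^\infty(\overline D\times O)$,
$$\int_{\partial D\times O}\gamma U\,\phi\,(\xi\cdot n)M=\iint\big[U(\xi\cdot\nabla_y\phi+\mathsf G^*\phi)+g\phi\big]M,\tag{10}$$
$$\int_{\partial D\times O}(\gamma U)^2\phi\,(\xi\cdot n)M=\iint\big[U^2(\xi\cdot\nabla_y\phi+\mathsf G^*\phi)+2(gU-|\mathsf DU|^2)\phi\big]M.\tag{11}$$

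*Proof. Step 1: (8) holds in distributions whenever $q\in L^\infty(O)$ and $\mathsf Gq\in L^\infty_{\rm loc}$.*

For (B) the identity is algebraic. For (FP), elliptic regularity gives $q\in H^2_{\rm loc}$. For (LFP) with $\mathsf G=\mathsf A$, the function $q$ is locally Lipschitz on almost every ray.

For (LFP) with $\mathsf G=\mathcal L$, let $q_\tau=((Fq)*\varrho_\tau)/F$, where $\varrho_\tau$ is a mollifier. These functions are smooth and uniformly bounded, and they converge to $q$ almost everywhere. Moreover
$$F\mathcal Lq_\tau=(F\mathcal Lq)*\varrho_\tau+(Fq)*\operatorname{div}(z\varrho_\tau)\to F\mathcal Lq\quad\text{in }L^2_{\rm loc}.$$
Identity (8) for $q_\tau-q_{\tau'}$ shows that $\mathsf Dq_\tau$ is Cauchy in $L^2_{\rm loc}$. So (8) passes to the limit.

*Step 2.* The function $U_\delta=S_\delta U$ solves the same equation with source
$$g_\delta=S_\delta g+\sum_i(\xi\cdot\nabla\theta_i)\int U(y+\delta z)\varphi_i\,dz.$$
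Since $\sum\nabla\theta_i=0$, we have $g_\delta\to g$ in $L^2(D\times K)$. Step 1 applies for each $y$. Hence (10) and (11) hold for $U_\delta$ and for $U_\delta-U_{\delta'}$, with their classical boundary values.

By (11), $\mathsf DU_\delta$ is bounded in $L^2(D\times K)$. Thus $\mathsf DU$ belongs to this space, and $\mathsf DU_\delta=S_\delta\mathsf DU\to\mathsf DU$ strongly. Now (11) gives
$$\int_{\partial D\times O}(U_\delta-U_{\delta'})^2\phi\,(\xi\cdot n)M\to0\qquad(\delta,\delta'\to0)$$
for each test function $\phi$. The squares are uniformly bounded, so this extends to all $\phi\in L^1(|\xi\cdot n|M)$. Take $\phi=\mathbf 1_K\operatorname{sign}(\xi\cdot n)$. The boundary values then converge in $L^2_{\rm loc}(|\xi\cdot n|M)$, and both identities pass to the limit. ∎

Identity (10) determines $\gamma U$ on $\{\xi\cdot n\neq0\}$. It is stable under weak-* limits, and it extends to test functions that are only Lipschitz in $y$. With $D=(0,t_0)\times\Omega$, the lemma gives a meaning to the initial and boundary conditions for bounded $h$.

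**Proposition 5.** If $h_{\rm in}=f_{\rm in}/F$ is bounded, then (1)–(2) has a unique solution with $h$ bounded. It satisfies $\inf h_{\rm in}\le h\le\sup h_{\rm in}$ and, with norms in $L^2(F\,dx\,dv)$,
$$\operatorname*{ess\,sup}_t\|h(t)\|\le\|h_{\rm in}\|,\qquad\int_0^\infty\!\!\iint(h-\Pi h)^2\nu F\le C\varepsilon^{2s}\|h_{\rm in}\|^2.\tag{12}$$
The solution map therefore extends by continuity to $f_{\rm in}\in L^2(F^{-1})$.

*Proof.* Write (2) as $\gamma_-h=\mathcal B\gamma_+h$, and give $\Sigma_\pm$ the measure $\varepsilon^{1-2s}|v\cdot n|F$. The operator $\mathcal B$ is Markov and preserves this measure, so its adjoint $\mathcal B^*$ is an $L^1$ contraction. For $\phi\in C_c^\infty([0,\infty)\times\overline\Omega\times\mathbb R^d)$ put
$$\mathcal T\phi=-\partial_t\phi-\varepsilon^{1-2s}v\cdot\nabla_x\phi-\varepsilon^{-2s}\mathcal L^*\phi .$$
Integrate against $j'(\phi)F$, where $j(z)=\sqrt{\tau^2+z^2}-\tau$. Use $j'(\phi)\mathcal L^*\phi\le\mathcal L^*j(\phi)$ and (7), and let $\tau\to0$. This gives
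$$\|\phi(0)\|_1\le\|\mathcal T\phi\|_1+\|\gamma_+\phi\|_1-\|\gamma_-\phi\|_1\le\|\mathcal T\phi\|_1+\|\gamma_+\phi-\mathcal B^*\gamma_-\phi\|_1 .$$
By Hahn–Banach there are functions $h$ and $h_+$, bounded by $\|h_{\rm in}\|_\infty$, such that for all $\phi$
$$\int_0^\infty\!\!\iint h\,\mathcal T\phi\,F+\int_0^\infty\!\!\int_{\Sigma_+}h_+(\gamma_+\phi-\mathcal B^*\gamma_-\phi)=\iint h_{\rm in}\phi(0)F .$$
Comparison with (10) shows that $h$ is a solution, with $\gamma_+h=h_+$.

For any bounded solution, use (11) with $\phi=\vartheta(t)\chi_R(v)$, $\vartheta\ge0$, and let $R\to\infty$. The wall term vanishes if $a\equiv0$. Otherwise its limit is nonnegative, by Jensen's inequality. With (7), we get for almost every $t$
$$\|h(t)\|^2+2\varepsilon^{-2s}\int_0^t\!\!\iint|\mathsf Dh|^2F\le\|h_{\rm in}\|^2 .$$
This gives uniqueness and, by (9), the estimates (12). The two-sided bound follows by subtracting a constant. ∎

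## 3. The extension problem

From now on $S_\delta$ refers to $D=\Omega$, and $r=|w|$. Define the radial lift
$$\Lambda\psi(x,w)=\chi(r)\,S_{r^k}\psi(x),\qquad Z_\psi=\Lambda\psi-\psi .$$

**Lemma 6.** For $\psi\in H^s(\Omega)$,
$$\|Z_\psi\|_\circ+\mathfrak a(Z_\psi)^{1/2}+\|\mathsf AZ_\psi\|_*+\|\mathsf A^*Z_\psi\|_*+\|T\Lambda\psi\|_*+\|\sqrt a\,Z_\psi\|_{L^2(\mu)}\le C\|\psi\|_{H^s},$$
and $\|\mathsf A^*(\zeta_RZ_\psi)-\mathsf A^*Z_\psi\|_*\to0$ as $R\to\infty$. Also
$$\|S_\delta\psi-\psi\|_{L^2}+\delta\|\nabla S_\delta\psi\|_{L^2}\le C\delta^s\|\psi\|_{H^s},\tag{13}$$
and $S_\delta\psi\to\psi$ in $L^2(\partial\Omega)$ if $s>1/2$.

*Proof.* Let $I(\delta)=\delta^{-d}\iint_{|x-y|\le2\delta}|\psi(x)-\psi(y)|^2$, with $x,y\in\Omega$. Both $\sup\delta^{-2s}I(\delta)$ and $\int_0^1I(\delta)\delta^{-1-2s}d\delta$ are at most $C\|\psi\|_{H^s}^2$.

The kernel of $S_\delta$ is $O(\delta^{-d})$, is supported in $|x-y|\le\delta$, and has integral one. Its derivatives by $\delta\nabla_x$, $\delta\partial_\delta$ and $(\delta\partial_\delta)^2$ obey the same bound and have integral zero. Hence
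$$\|S_\delta\psi-\psi\|_{L^2}^2+\|\delta\nabla S_\delta\psi\|_{L^2}^2+\sum_{j=1}^2\|(\delta\partial_\delta)^jS_\delta\psi\|_{L^2}^2\le CI(\delta).$$
This proves (13).

Under $\delta=r^k$, the radial part of $|w|^{1-k}m\,dw$ is a multiple of $\delta^{-1-2s}d\delta$. So $\|T\Lambda\psi\|_*$ and $\|(r\partial_r)^jZ_\psi\|_\circ$, $j=0,1,2$, are at most $C\|\psi\|_{H^s}$. On radial functions, $r^{k-1}\mathsf A$ and $r^{k-1}\mathsf A^*$ are polynomials of degree at most two in $r\partial_r$. The interior bounds follow, and the cutoff statement follows by dominated convergence.

Now let $s>1/2$. For $x\in\partial\Omega$, the kernel bounds give
$$|\delta\partial_\delta S_\delta\psi(x)|^2\le C\delta^{-2d}\iint_{(\Omega\cap B_\delta(x))^2}|\psi(y)-\psi(z)|^2dy\,dz.$$
Therefore $\|\delta\partial_\delta S_\delta\psi\|^2_{L^2(\partial\Omega)}\le CI(\delta)/\delta$. For smooth $\psi$, integration in $\delta$ and Hardy's inequality give
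$$\|S_\delta\psi-\psi\|_{L^2(\partial\Omega)}\le C\delta^{s-1/2}\|\psi\|_{H^s},\qquad\int_0^1\|S_\delta\psi-\psi\|^2_{L^2(\partial\Omega)}\frac{d\delta}{\delta^{2s}}\le C\|\psi\|_{H^s}^2 .$$
Both extend to $H^s$ by density. The radial part of $\mu$ is a multiple of $\delta^{-2s}d\delta$, which is integrable at infinity. This proves the boundary estimate. ∎

The next lemma shows that (3) alone forces both the regularity of $u$ and the value at the wall.

**Lemma 7.** Let $u\in L^\infty(\Omega)$ and $b\in L^\infty(\partial\Omega)$, and let $H$ be a bounded solution of (3)–(4). Then
$$\|u\|_{H^s}\le C\big(\|H-u\|_\circ+\|u\|_{L^2}\big)\qquad\text{and}\qquad ab=a\,u|_{\partial\Omega}.$$
In particular, $H$ is an extension of $u$.

*Proof.* Put $W=H-u$ and $W_\delta(x,w)=W(x,\delta^{1/k}w)$. By homogeneity,
$$T(u+W_\delta)=\delta^{-1}\mathsf AW_\delta.\tag{14}$$
For a compact annulus $K\subset\mathbb R^d_*$, let $e(\delta)=\|W_\delta\|_{L^2(\Omega\times K)}$. A change of variables gives
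$$e(\delta)\le C_K\delta^s\|W\|_\circ,\qquad\int_0^1e(\delta)^2\delta^{-1-2s}d\delta\le C_K\|W\|_\circ^2 .$$

*Regularity.* Choose smooth $\phi_j$ supported in $K$ such that $\int w\phi_jm\,dw$ is the $j$-th unit vector. Testing (14) in $w$ gives
$$\partial_ju=-\operatorname{div}_x\int w\,\phi_jW_\delta\,m\,dw+\delta^{-1}\int W_\delta\,\mathsf A^*\phi_j\,m\,dw\quad\text{in }\Omega.$$
Both integrals have $L^2(\Omega)$ norm at most $Ce(\delta)$. Average this identity at the points $x+\delta z$ against $\varphi_i(z)$ and against $z_j\varphi_i(z)$. We obtain
$$\|S_\delta u\|_{H^1}+\|\partial_\delta S_\delta u\|_{L^2}\le C\big(\delta^{-1}e(\delta)+\|u\|_{L^2}\big).$$
Hardy's inequality then yields
$$\int_0^1\big(\|u-S_\delta u\|_{L^2}+\delta\|S_\delta u\|_{H^1}\big)^2\frac{d\delta}{\delta^{1+2s}}\le C\big(\|W\|_\circ^2+\|u\|_{L^2}^2\big).$$
This bounds $u$ in the interpolation space $(L^2(\Omega),H^1(\Omega))_{s,2}=H^s(\Omega)$.

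*Wall value.* Let $s>1/2$ and $V_\delta=u+W_\delta-S_\delta u$. Then
$$TV_\delta=\delta^{-1}\mathsf AW_\delta-TS_\delta u,$$
and $\|V_\delta\|_{L^2(\Omega\times K)}=O(\delta^s)$ by (13). Test this equation with $\phi(x,w)\,(1-\operatorname{dist}(x,\partial\Omega)/\delta)_+$, where $\phi\in C_c^\infty(\overline\Omega\times\mathbb R^d_*)$. The second factor has gradient at most $1/\delta$ and support of measure $O(\delta)$. By (10), (13) and Cauchy–Schwarz,
$$\int_\Sigma\big(\gamma H(x,\delta^{1/k}w)-S_\delta u(x)\big)\phi\,(w\cdot n)\,m=O(\delta^{s-1/2}).$$
So $\gamma H(x,\delta^{1/k}w)\to u|_{\partial\Omega}$ weakly-* in $L^\infty(\Sigma)$ as $\delta\to0$. Condition (4) is invariant under dilations of $w$. In the limit it reads $u=(1-a)u+ab$ on $\partial\Omega$. ∎

Let $\mathcal X$ be the linear space of those $u\in H^s\cap L^\infty$ that have an extension.

**Proposition 8.** The extension $H$ of $u\in\mathcal X$ is unique. With $W=H-u$, define for $\psi\in H^s$
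$$\mathcal E(u,\psi)=-\langle W,\,T\Lambda\psi+\mathsf A^*Z_\psi\rangle+\int_{\Sigma_+}aWZ_\psi\,d\mu.\tag{15}$$
Then $|\mathcal E(u,\psi)|\le C\|u\|_{H^s}\|\psi\|_{H^s}$, formula (5) holds, and
$$\mathcal E(u,u)=\mathfrak a(W)+\frac12\int_{\Sigma_+}a(2-a)W^2d\mu\ \ge\ C^{-1}\|u\|_{H^s}^2-\|u\|_{L^2}^2.\tag{16}$$

*Proof.* We use $\|U\|_\circ^2\le C\mathfrak a(U)$, valid whenever $\|U\|_\circ<\infty$. For (FP) this is Hardy's inequality. It follows by integrating $\operatorname{div}(w|w|^{-2}m)=-6s|w|^{-2}m$ against $\zeta_RU^2$.

*Energy estimate.* Put $Z=Z_u$ and $U=H-\Lambda u=W-Z$. Then
$$TU=\mathsf AU+g,\qquad g=\mathsf AZ-T\Lambda u .$$
Since $Z$ is radial, the trace of $U$ on $\Sigma_-$ is $(1-a)W(x,w^*)-Z$. We have
$$(W-Z)^2-((1-a)W-Z)^2=a(2-a)W^2-2aWZ.$$
Thus (11) with $\phi=\zeta_R$ reads
$$\int_{\Sigma_+}\Big[\tfrac12a(2-a)W^2-aWZ\Big]\zeta_R\,d\mu+\iint\Big[\zeta_R|\mathsf DU|^2-\tfrac12U^2\mathsf A^*\zeta_R\Big]m=\langle g,\zeta_RU\rangle .$$
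The first bracket is at least $\frac14aW^2-aZ^2$. Also $r^{k-1}\mathsf A^*\zeta_R\to r^{k-1}\mathsf A^*1$ pointwise and boundedly, while $\|U\|_\circ$ and $\|g\|_*$ are finite. Letting $R\to\infty$, we find that all terms are finite and
$$\mathfrak a(U)+\int_{\Sigma_+}\Big[\tfrac12a(2-a)W^2-aWZ\Big]d\mu=\langle g,U\rangle.\tag{17}$$
With Lemma 6 this gives
$$\|W\|_\circ+\mathfrak a(W)^{1/2}+\|\sqrt a\,W\|_{L^2(\mu)}\le C\|u\|_{H^s}.\tag{18}$$
Uniqueness follows by linearity. The bound on (15) follows from (18) and Lemma 6.

*Flux formula.* Let $\psi$ be smooth. Apply (10) to $H$ with the radial test function $\phi=\zeta_RZ_\psi$. Since $\langle u,T\phi\rangle=0$ by oddness,
$$\int_{\Sigma_+}aW\zeta_RZ_\psi\,d\mu=\langle W,\zeta_R(T\Lambda\psi-T\psi)\rangle+\langle W,\mathsf A^*(\zeta_RZ_\psi)\rangle .$$
Hence $-\langle W,\zeta_RT\psi\rangle\to\mathcal E(u,\psi)$. As $s<1$, we also have $\|\chi_{1/R}T\psi\|_*\to0$. This proves (5).

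*Diagonal.* By oddness, $\langle W,T\Lambda u\rangle=\langle U,T\Lambda u\rangle=\langle U,\mathsf AZ-g\rangle$. Inserting this and (17) in (15) gives
$$\mathcal E(u,u)=\mathfrak a(U)-\langle U,(\mathsf A+\mathsf A^*)Z\rangle-\langle Z,\mathsf A^*Z\rangle+\frac12\int_{\Sigma_+}a(2-a)W^2d\mu .$$
Integrating by parts in $w$, with the cutoffs $\zeta_R$, shows that the first three terms add up to $\mathfrak a(U+Z)$. The inequality in (16) now follows from Lemma 7. ∎

## 4. Limits of the resolvents

Let $h_{\rm in}$ be bounded, and put $h_\varepsilon=f_\varepsilon/F$ and $\rho_\varepsilon=\Pi h_\varepsilon$. Define
$$\eta=\varepsilon^{1/k},\qquad w=\eta v,\qquad m_\varepsilon(w)=\eta^{-\beta}F(w/\eta),\qquad\nu_\varepsilon(w)=(\eta^2+|w|^2)^{(1-k)/2}.$$
Then $m_\varepsilon\le C(\eta+|w|)^{-\beta}$, and $m_\varepsilon\to m$ locally uniformly on $\mathbb R^d_*$. For (FP) the derivatives converge too. The relation between $\beta$, $s$ and $k$ gives
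$$\varepsilon^{1-2s}vF\,dv=w\,m_\varepsilon\,dw,\qquad\varepsilon^{-2s}\nu F\,dv=\nu_\varepsilon m_\varepsilon\,dw .$$
From (12) and the bound on $m_\varepsilon$,
$$\int_0^\infty\!\!\iint\big(h_\varepsilon(t,x,w/\eta)-\rho_\varepsilon\big)^2\nu_\varepsilon m_\varepsilon\le C,\qquad\int_{|w|<r}\frac{|w|^2m_\varepsilon}{\nu_\varepsilon}\,dw\le C(r+\eta)^{2k(1-s)}.\tag{19}$$
From (12) and the uniform bound on $h_\varepsilon$,
$$h_\varepsilon-\rho_\varepsilon\to0\quad\text{in }L^2((0,t_0)\times\Omega\times\mathbb R^d;F).\tag{20}$$

For bounded $q(v)$ define $\mathcal C_\varepsilon(q,\phi)=\varepsilon^{-2s}\int q\,\mathcal L^*[\phi(\eta\,\cdot)]\,F\,dv$, and put $q^\flat(w)=q(w/\eta)-\Pi q$. By (7) we may subtract $\Pi q$ from $q$, which gives
$$\mathcal C_\varepsilon(q,\phi)=\begin{cases}\int q^\flat\operatorname{div}(m_\varepsilon\nabla\phi)\,dw&\text{(FP)},\\[2pt]-\int q^\flat\,w\cdot\nabla\phi\;m_\varepsilon\,dw-\int(q-\Pi q)\,\big((-\Delta)^s\phi\big)(\eta v)\,F\,dv&\text{(LFP)},\\[2pt]-\int q^\flat\phi\,\nu_\varepsilon m_\varepsilon\,dw&\text{(B)}.\end{cases}\tag{21}$$

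**Proposition 9.** Let $\lambda>0$. Every weak-* limit point $u$ of $u_\varepsilon=\lambda\int_0^\infty e^{-\lambda t}\rho_\varepsilon\,dt$ belongs to $\mathcal X$ and satisfies
$$\lambda(u-\rho_{\rm in},\psi)_{L^2}+\mathcal E(u,\psi)=0\qquad\text{for all }\psi\in H^s(\Omega).\tag{22}$$

*Proof.* Let $\hat h_\varepsilon=\lambda\int_0^\infty e^{-\lambda t}h_\varepsilon\,dt$ and $H_\varepsilon(x,w)=\hat h_\varepsilon(x,w/\eta)$, and transform the traces in the same way. By (10), for $\phi\in C_c^\infty(\overline\Omega\times\mathbb R^d)$,
$$\lambda\iint(\hat h_\varepsilon-h_{\rm in})\,\phi(x,\eta v)F+\int_\Sigma\gamma H_\varepsilon\,\phi\,(w\cdot n)m_\varepsilon=\iint H_\varepsilon\,T\phi\;m_\varepsilon+\int_\Omega\mathcal C_\varepsilon(\hat h_\varepsilon,\phi)\,dx.\tag{23}$$
The trace satisfies (4) with a uniformly bounded $b_\varepsilon$, determined by
$$\int_{w\cdot n>0}(\gamma H_\varepsilon-b_\varepsilon)(w\cdot n)\,m_\varepsilon\,dw=0.\tag{24}$$
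Pass to a subsequence along which $u_\varepsilon$, $H_\varepsilon$, $\gamma H_\varepsilon$ and $b_\varepsilon$ converge weakly-*. Call $H$ the limit of $H_\varepsilon$. By (19), Jensen's inequality in $t$ and lower semicontinuity, $\|H-u\|_\circ<\infty$.

First let $\phi$ vanish near $w=0$. The first term of (23) tends to zero, since only velocities $|v|\ge c/\eta$ contribute. By (20) and (21), the last term tends to $\langle H-u,\mathsf A^*\phi\rangle$. So $H$ solves (3)–(4) for some bounded $b$. Lemma 7 gives $u\in\mathcal X$.

Next take $\phi=\psi(x)\chi_R(w)$ with $\psi\in C^\infty(\overline\Omega)$. The four terms of (23) behave as follows.

- The first tends to $\lambda(u-\rho_{\rm in},\psi)$, by (20).
- The wall term vanishes if $a\equiv0$. Otherwise, by (24), it equals $\int_{\Sigma_+}a\psi(\gamma H_\varepsilon-b_\varepsilon)(\chi_R-1)(w\cdot n)m_\varepsilon$. This is $O(R^{k(1-2s)})$ uniformly in $\varepsilon$.
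- In the transport term, oddness lets us replace $H_\varepsilon$ by $H_\varepsilon-u_\varepsilon$. By (19), the region $|w|<r$ then contributes $O((r+\eta)^{k(1-s)})$. So this term tends to $\langle H-u,\chi_RT\psi\rangle$.
- The last term is $O(R^{-2sk})$ uniformly in $\varepsilon$, by (7).

Let $\varepsilon\to0$ and then $R\to\infty$. By (5) we obtain (22) for smooth $\psi$, and hence for all $\psi\in H^s$ by density. ∎

## 5. Proofs of Theorems 1 and 3

### 5.1 Construction of the form

By Proposition 8, the map $Ju=(u,\cdot)_{L^2}+\mathcal E(u,\cdot)$ extends to a bounded map from $\overline{\mathcal X}\subset H^s$ into $(H^s)'$. It satisfies $(Ju)(u)\ge C^{-1}\|u\|_{H^s}^2$, so its range is closed.

Apply Proposition 9 with $\lambda=1$ and $h_{\rm in}$ independent of $v$. It shows that the range contains $L^\infty(\Omega)$, which is dense in $(H^s)'$. Hence $J$ is onto. A functional vanishing on $\overline{\mathcal X}$ therefore has the form $Ju$ with $(Ju)(u)=0$, and so it is zero.

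Thus $\overline{\mathcal X}=H^s$, and $\mathcal E$ extends uniquely to $H^s\times H^s$ with the stated bounds. In particular (22) has exactly one solution.

Now let $u\in H^s\cap L^\infty$. Let $u_\lambda\in\mathcal X$ be given by Proposition 9 with $h_{\rm in}=u$, and let $H_\lambda$ be its extension. By construction, $u_\lambda$, $H_\lambda$ and their traces are bounded by $\|u\|_\infty$. Testing (22) with $u_\lambda-u$ gives
$$\lambda\|u_\lambda-u\|_{L^2}^2+\mathcal E(u_\lambda-u,u_\lambda-u)=-\mathcal E(u,u_\lambda-u).$$
So as $\lambda\to\infty$, $u_\lambda$ stays bounded in $H^s$ and tends to $u$ in $L^2$. By (18), a weak-* limit of $H_\lambda$ solves (3)–(4) for $u$ and some bounded $b$. By Lemma 7, $u\in\mathcal X$.

If $0\le\rho_{\rm in}\le1$, the solution of (22) lies in $[0,1]$, by Propositions 5 and 9. This is the Markov property. To finish Theorem 1, it remains to prove symmetry.

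### 5.2 Symmetry for (FP)

Take $u_1,u_2\in\mathcal X$, with $U_i,W_i,Z_i,g_i$ as in Proposition 8. Write $\check V(x,w)=V(x,-w)$, so that $T\check U_2=-\mathsf A\check U_2-\check g_2$. The approximation in Lemma 4 justifies the identity
$$\int_\Sigma U_1\check U_2\,\zeta_R\,(w\cdot n)m=\iint\zeta_R(g_1\check U_2-U_1\check g_2)m+\iint(U_1\nabla_w\check U_2-\check U_2\nabla_wU_1)\cdot\nabla\zeta_R\;m .$$
The last term tends to zero, because $U_i/|w|$ and $\nabla_wU_i$ lie in $L^2(m)$.

On $\Sigma_+$ we have $\check U_i(w)=(1-a)W_i(-w^*)-Z_i$. The map $w\mapsto-w^*$ is an involution of $\Sigma_+$ that preserves $\mu$. So the terms on the left containing both $W_1$ and $W_2$ cancel, and we obtain
$$\int_{\Sigma_+}a(W_2Z_1-W_1Z_2)\,d\mu=\langle U_2,\check g_1\rangle-\langle U_1,\check g_2\rangle .$$
Since $\check g_2=\mathsf AZ_2+T\Lambda u_2$, formula (15) gives
$$\langle U_1,\check g_2\rangle=-\mathcal E(u_1,u_2)+\int_{\Sigma_+}aW_1Z_2\,d\mu+\iint\nabla_wZ_1\cdot\nabla_wZ_2\;m .$$
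The same holds with the indices exchanged. Hence $\mathcal E(u_1,u_2)=\mathcal E(u_2,u_1)$.

### 5.3 Theorem 3(a), and symmetry for (B) and (LFP)

We first recall why the billiard flow is defined almost everywhere in a Lipschitz domain. By the area formula, almost every line meets $\partial\Omega$ at finitely many points, transversally and at points where $n$ exists. The same formula shows that the billiard map preserves the finite measure $|\omega\cdot n|\,d\sigma\,d\omega$. By Poincaré recurrence, the sum of the successive chord lengths diverges almost everywhere. So the flow exists for all time and preserves $dx\,d\omega$.

For $u\in C^\infty(\overline\Omega)$ define
$$\tilde u(\ell;x,\omega)=u(x)+\int_0^\ell p_t\;\omega_t\cdot\nabla u(X_t)\,dt .$$
This is the mean value of $u$ at time $\ell$ on a trajectory that stops at each reflection with probability $a$. It generalizes the extension by constants of [CMP2]. In particular $|\tilde u(\ell)-u(x)|\le C\min(\ell,1)$.

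Define probability densities in $\ell>0$, for (B), (LFP) and (FP) with $d=1$ respectively:
$$P(r,\ell)=\frac{e^{-\ell/r^k}}{r^k},\qquad P(r,\ell)=\frac{2s\,r^{2s}}{(r+\ell)^{1+2s}},\qquad P(r,\ell)=\frac{1}{\Gamma(2s)\,\ell}\Big(\frac{r^3}{9\ell}\Big)^{2s}e^{-r^3/(9\ell)} .$$
In these three cases $\mathsf A$ acts only on $r$. Differentiation gives
$$r\,\partial_\ell P=\mathsf AP,\qquad r\,P(r,0)=-\mathsf A1 .$$
We claim that the extension of $u$ is
$$H(x,-r\omega)=\int_0^\infty P(r,\ell)\,\tilde u(\ell;x,\omega)\,d\ell .$$

- Along a chord, $\tilde u(\ell;x+t\omega,\omega)=\tilde u(\ell+t;x,\omega)$. Hence $TH=rP(r,0)u+\int r\,\partial_\ell P\;\tilde u\,d\ell=\mathsf A(H-u)$.
- At an exit point $y$, $\tilde u(\ell;y,\omega)=(1-a)\tilde u(\ell;y,\omega^*)+au(y)$. By Fubini, the limits along chords are the traces in (10). So (4) holds.
- The density $P(1,\cdot)$ has finite moments of every positive order below $2s$. Thus $|H-u|\le C\min(1,r^{k\alpha})$ for $s<\alpha<\min(1,2s)$, and $\|H-u\|_\circ<\infty$.

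This proves the claim.

Let $Q(\ell)=\int_0^\ell(\ell-t)c_{u,\psi}(t)\,dt$. Then $Q'(\ell)=\iint(\tilde u(\ell)-u)\,\omega\cdot\nabla\psi\,dx\,d\omega$, so $|Q|\le C\min(\ell^2,\ell)$.

Time reversal $(x,\omega)\mapsto(X_t,-\omega_t)$ preserves both the measure and $p_t$. Hence $c_{u,\psi}=c_{\psi,u}$. If $a\equiv0$, invariance of the measure also gives
$$2Q(\ell)=\iint(u(X_\ell)-u(x))(\psi(X_\ell)-\psi(x))\,dx\,d\omega,$$
so $Q$ is bounded. In every case $Q(\ell)\ell^{-1-2s}$ is integrable.

By (5) and an integration by parts in $\ell$,
$$\mathcal E(u,\psi)=-\lim_{R\to\infty}c_F\int_0^\infty\!\!\int_0^\infty\chi(r/R)\,r^{d-\beta}\,\partial_\ell P(r,\ell)\,Q(\ell)\,d\ell\,dr .$$
By homogeneity, $\int_0^\infty r^{d-\beta}|\partial_\ell P|\,dr=C\ell^{-1-2s}$. Dominated convergence gives (6) with
$$\kappa=\frac{2sc_F}{k}\int_0^\infty z^{2s-1}P(1,z)\,dz,$$
which has the stated values. The form (6) is symmetric, and smooth functions are dense in $H^s$. This completes the proofs of Theorems 1 and 3(a). ∎

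### 5.4 Theorem 3(b)

By the construction in §5.1, the extension $H$ of $u\ge0$ is nonnegative. It solves $TH=\mathsf AH$, so it is smooth in $\Omega\times\mathbb R^d_*$ by Hörmander's theorem.

Bony's maximum principle [Bo] says that the zero set of $H$ is invariant under the flows of $\pm\partial_{w_j}$ and under the forward flow of the drift of $\mathsf A-T$. Since $\mathbb R^d_*$ is connected, the zero set has the form $E\times\mathbb R^d_*$, with $E$ closed in $\Omega$. The drift moves $x$ in every direction as $w$ varies, so $E$ is also open. We cannot have $H\equiv0$, because $\|H-u\|_\circ<\infty$ and $u\neq0$. Thus $H>0$.

Choose $x_0$ with $\psi(x_0)>0$ and a ball $B=B(x_0,2\varrho)\Subset\Omega$. Set
$$\underline H=r^{6s}\big(\varrho^2-|x-x_0|^2+r^2\big).$$
Since $\mathsf Ar^p=p(p-6s)r^{p-2}$, for small $r_0<\varrho$ we have
$$(\mathsf A-T)\underline H=r^{6s}\big(12s+4+2w\cdot(x-x_0)\big)>0\qquad\text{in }B\times\{0<r<r_0\}.$$
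For small $c>0$, the function $c\underline H-H$ is nonpositive at $r=r_0$, on $\partial B$, and in the limit superior as $r\to0$. It has no interior maximum. So $H\ge c\underline H$, and therefore
$$y(r):=\iint H(x,r\omega)\psi(x)\,dx\,d\omega\ge c'r^{6s}\qquad\text{for small }r .$$

Integrating the equation against $\psi(x)\,dx\,d\omega$ gives
$$(r^{1-6s}y')'=-r^{d-\beta}\iint H(x,r\omega)\,\omega\cdot\nabla\psi\,dx\,d\omega .$$
On $\operatorname{supp}\psi$ we have $H=H-u$. So the right side is integrable on $(0,\infty)$, and by (5) its integral is $\mathcal E(u,\psi)/c_F$. Hence $r^{1-6s}y'$ has limits at $0$ and at $\infty$.

The limit at $\infty$ is zero, because $y$ is bounded. We have $y(0+)=0$, because $\|H-u\|_\circ<\infty$. The lower bound on $y$ then makes the limit at $0$ positive. So $\mathcal E(u,\psi)<0$.

If $\Omega$ is not convex, neither is $\overline\Omega$. We can then choose the supports so that no segment joining them lies in $\Omega$. For $a\equiv1$, the form (6) vanishes on such a pair. ∎

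## 6. Proof of Theorem 2

By (12) and density, we may assume that $h_{\rm in}$ is bounded. Put $\rho=e^{-t\mathscr A}\rho_{\rm in}$. By Proposition 9, every weak-* limit point of $\rho_\varepsilon$ has Laplace transform $(\lambda+\mathscr A)^{-1}\rho_{\rm in}$. Hence the whole family $\rho_\varepsilon$ converges weakly-* to $\rho$. By (20), it suffices to show that this convergence is strong.

*Compactness in time.* For $\psi\in C_c^\infty(\Omega)$ let $y_\varepsilon(t)=\iint h_\varepsilon\,\psi(x)\chi_1(\eta v)F$. Then
$$y_\varepsilon'=\iint\big(h_\varepsilon(t,x,w/\eta)-\rho_\varepsilon\big)\chi_1\,T\psi\;m_\varepsilon+\int_\Omega\psi\,\mathcal C_\varepsilon(h_\varepsilon,\chi_1)\,dx .$$
This is bounded in $L^2(0,t_0)$, by (19) and (7). With (20), it follows that
$$\int\rho_\varepsilon\psi\,dx\to\int\rho\psi\,dx\quad\text{strongly in }L^2(0,t_0).\tag{25}$$

*Compactness in space.* We use the averaging lemma of DiPerna and Lions [DL]: if $G\in L^2(\mathbb R^{1+2d})$ and $(\partial_t+w\cdot\nabla_x)G\in L^2_{t,x}H^{-N}_w$, then for $\varphi\in C_c^\infty$ the $H^\alpha_{t,x}$ norm of $\int G\varphi\,dw$ is controlled by these two norms, where $\alpha=1/(2N+2)$. Rescaling time shows that the resulting $L^2_tH^\alpha_x$ bound is unchanged when $\partial_t$ is multiplied by any positive constant.

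Let $G_\varepsilon=m_\varepsilon(w)\,h_\varepsilon(t,x,w/\eta)$. By (21), $(\eta^{\beta-d}\partial_t+T)G_\varepsilon$ is bounded in $L^\infty_{t,x}H^{-N}_{\rm loc}(\mathbb R^d_*)$ for $N>2+d/2$. Fix a nonzero $\varphi\ge0$ in $C_c^\infty(\mathbb R^d_*)$, and put
$$\rho_{\varepsilon,r}=\frac{\int G_\varepsilon\,\varphi(w/r)\,dw}{\int m_\varepsilon\,\varphi(w/r)\,dw}.$$
After localization, the averaging lemma bounds $\rho_{\varepsilon,r}$ locally in $L^2_tH^\alpha_x$, for each fixed $r$. By (19) and Cauchy–Schwarz,
$$\limsup_{\varepsilon\to0}\|\rho_{\varepsilon,r}-\rho_\varepsilon\|_{L^2_{t,x}}\le Cr^{sk}.$$
Let $\varrho_\tau$ be a mollifier in $x$. On compact subsets of $(0,t_0)\times\Omega$ we obtain
$$\limsup_{\varepsilon\to0}\|\rho_\varepsilon-\rho_\varepsilon*\varrho_\tau\|_{L^2}\le Cr^{sk}+C_r\tau^\alpha .$$
By (25) and dominated convergence, $\rho_\varepsilon*\varrho_\tau\to\rho*\varrho_\tau$ in $L^2$ on these sets. Let $\tau\to0$ and then $r\to0$. This gives $\rho_\varepsilon\to\rho$ in $L^2_{\rm loc}$. Since $\rho_\varepsilon$ is uniformly bounded, the convergence holds in $L^2((0,t_0)\times\Omega)$. ∎
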